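\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{maintheorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{rk}{Remark}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lema}{Lemma}[subsection]

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\EE}{{\mathbb{E}}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\V}{{\mathcal{V}}}

\begin{document}

\title[Robust transitivity for conservative endomorphisms]{Robust transitivity and stable ergodicity are dense among conservative endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
On every closed connected manifold and for every $2\leq r\leq\infty$, we show that a $C^1$-open and $C^r$-dense set of non-invertible volume preserving maps are $C^1$-robustly transitive and stably ergodic, with exponential decay of correlations. Transitivity also persists under perturbations that do not preserve the volume. No form of hyperbolicity is assumed. As a consequence, every smooth self-covering with at least two sheets, in dimension at least two, is homotopic to a robustly transitive map having neither critical points nor a dominated splitting.
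\end{abstract}

\maketitle

\section{Introduction and Statement of the Main Results}

A basic problem in dynamics is to decide when a system is indecomposable and remains so after perturbation. A map is \emph{transitive} if some forward orbit is dense, and \emph{robustly transitive} if all $C^1$-close maps are transitive. A volume preserving map is \emph{stably ergodic} if all $C^1$-close volume preserving maps of class $C^2$ are ergodic. For diffeomorphisms these properties are tied to hyperbolicity. Robustly transitive diffeomorphisms are Anosov on surfaces \cite{m} and have a dominated splitting in any dimension \cite{bdp}, while KAM theory provides $C^\infty$-open sets of conservative diffeomorphisms that are not transitive \cite{x}. Pugh and Shub \cite{ps} conjectured that stable ergodicity is $C^r$-dense among the partially hyperbolic ones. This was proved for the $C^1$ topology in \cite{acw}. When the center is one-dimensional, robust transitivity is also $C^1$-dense among them \cite{cp}.

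For non-invertible maps the picture depends on the presence of critical points. Robustly transitive maps of $\T^2$ with persistent critical points were found in \cite{br} and by Iglesias, Lizana and Portela \cite{ilp}. The latter authors asked which other manifolds carry such maps, and whether invariant cones are needed. It is now known that critical points force a dominated splitting, and with it restrictions on the topology \cite{lr,lppr}. Without critical points no domination is needed, as Lizana and Pujals observed in \cite{lp}. There, volume expansion appears as a necessary condition in the robust absence of domination, but it is not sufficient. Examples in particular homotopy classes of tori were built in \cite{lp,hg}. Andersson \cite{a} proved transitivity for the non-invertible area preserving maps in most homotopy classes of $\T^2$, and \cite{acs} gives stably ergodic examples on $\T^2$ without domination. We show here that, among non-invertible conservative maps, both robust properties are the general rule, on every manifold and in the smooth topology.

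We first set up the notation. Let $M$ be a closed connected Riemannian manifold of dimension $n\geq 2$, with volume $m$ normalized by $m(M)=1$. For $r\in\{2,3,\dots,\infty\}$, a {\bf conservative endomorphism} of class $C^r$ is a non-invertible $C^r$ map $f:M\to M$ such that $m(f^{-1}(A))=m(A)$ for every Borel set $A$. We write $\End^r_m(M)$ for the set of these maps. We say that $f$ is {\bf exact} if the tail $\sigma$-algebra $\bigcap_{j\geq0}f^{-j}(\mathcal B)$ is trivial modulo null sets, where $\mathcal B$ is the Borel $\sigma$-algebra. Exact maps are mixing, hence ergodic.

\begin{maintheorem}\label{principal}
For every $2\leq r\leq\infty$ there is a $C^1$-open and $C^r$-dense subset $\mathcal O^r$ of $\End^r_m(M)$ such that each $f\in\mathcal O^r$ has a neighborhood $\mathcal U_f$ in $C^1(M,M)$ with the following properties.
\begin{enumerate}
\item[1)] For every $g\in\mathcal U_f$ and every non-empty open set $V$, the volume of $M\setminus g^j(V)$ tends to zero exponentially fast. In particular $g$ is topologically mixing, and $f$ is robustly transitive.
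\item[2)] Every $g\in\mathcal U_f\cap\End^2_m(M)$ is exact, and there are $C>0$ and $\tau<1$, depending on $g$, such that
$$\Big|\int\varphi\cdot\psi\circ g^j\,dm-\int\varphi\,dm\int\psi\,dm\Big|\leq C\tau^j\|\varphi\|_{\mathrm{Lip}}\|\psi\|_{L^2}$$
for all $j\geq0$, all Lipschitz $\varphi$ and all $\psi\in L^2$. In particular $f$ is stably ergodic.
\end{enumerate}
\end{maintheorem}

Thus the conclusion of the Pugh--Shub conjecture holds for non-invertible maps, in the $C^r$ topology, with the hypothesis of partial hyperbolicity removed. For instance, the product of the doubling map with any conservative diffeomorphism, elliptic islands included, is approximated by robustly transitive and stably ergodic maps. The maps in item 1) are only $C^1$ and need not preserve the volume. To our knowledge, the published literature does not contain even the density of transitivity in $\End^\infty_m(M)$ for a general manifold.

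The proof follows pre-orbits chosen at random, and has three parts. We first perturb so that every covector grows, on average, when pulled back along them (Proposition \ref{prop1}). This is the \emph{virtual expansion} of Tsujii \cite{t2}, who showed that it makes the transfer operator quasi-compact on a Sobolev space; see \cite{dd} for an analogue for random diffeomorphisms. Our perturbation takes from \cite{t1} the idea that a tangency shared by many branches is too unlikely to occur anywhere. Quasi-compactness leaves finitely many exact components. Next we merge these components, by showing that an invariant set cannot adjust to a perturbation supported in a suitable small ball (Proposition \ref{prop2}). This step takes the place of accessibility and of the Hopf argument. Finally we turn the spectral gap into an inequality that survives $C^1$ perturbations (Proposition \ref{prop3}).

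Conservative maps have no critical points (Remark \ref{rk1}), so we produce no new examples with critical points, and two questions are not answered here. {\it Far from the conservative maps, does the absence of trapping regions imply robust transitivity on an open and dense set}? {\it Is there a counterpart of Theorem \ref{principal} for maps with critical points and unstable cones}?

For non-invertible maps without critical points, on the other hand, Theorem \ref{principal} fully answers the analogues of the two questions of \cite{ilp} recalled above, and a single argument covers all homotopy classes.

\begin{maintheorem}\label{teoB}
A homotopy class of maps of $M$ contains a non-invertible robustly transitive map without critical points if and only if it contains a smooth covering with at least two sheets. In that case it contains a map $f\in\mathcal O^\infty$ such that no map $C^1$-close to $f$ has a dominated splitting.
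\end{maintheorem}

On $\T^n$ this applies to every integer matrix $A$ with $|\det A|\geq2$.

Section \ref{sec2} contains the proof of Theorem \ref{principal}, with its three parts in subsections \ref{ss1}, \ref{ss2} and \ref{ss3}. Theorem \ref{teoB} is deduced in Section \ref{sec3}.

\section{Proof of Theorem \ref{principal}}\label{sec2}

Let $J_f=|\det Df|$. By a covering we mean a local diffeomorphism of $M$.

\begin{rk}\label{rk1}
Two simple facts will be used throughout.
\begin{enumerate}
\item[a)] If $f\in\End^r_m(M)$, then $m(B)\leq m(f(B))\leq\int_BJ_f\,dm$ for every ball $B$. So $J_f\geq1$, and $f$ is a covering with at least two sheets. The invariance of $m$ reads $\sum_{f(x)=y}J_f(x)^{-1}=1$ for all $y$. Hence $\min J_f>1$.
\item[b)] Let $F$ be a $C^1$ covering. Every $G$ that is $C^1$-close to $F$ can be written as $G=F\circ h$, where $h(x)$ is the point of $F^{-1}(G(x))$ nearest to $x$. The map $h$ is a diffeomorphism, it tends to the identity in the $C^1$ topology as $G$ tends to $F$, and it is $C^2$ if $F$ and $G$ are.
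\end{enumerate}
\end{rk}

For a covering $F$ and $0<s<1$, put
$$b_s(F)=\sup_{y\in M}\ \sup_{\xi\in T^*_yM,\ |\xi|=1}\ \sum_{F(x)=y}\frac{|DF_x^*\xi|^{-2s}}{J_F(x)}.$$
This quantity is continuous in the $C^1$ topology, and $b_s(F\circ G)\leq b_s(F)b_s(G)$. Following \cite{t2}, we consider the $C^1$-open sets
$$\V_s=\{f\in\End^2_m(M):\ b_s(f^N)<1\mbox{ for some }N\geq1\}.$$

\subsection{Expansion along pre-orbits}\label{ss1}

\begin{prop}\label{prop1}
Every $f\in\End^r_m(M)$ is a $C^r$-limit of maps of $\End^r_m(M)$ that belong to $\bigcup_{0<s<1}\V_s$.
\end{prop}

\subsubsection{\bf{Sketch of the Proof}}
Since the Jacobian is larger than one, a pre-orbit of length $N$ expands all covectors outside an exponentially thin set of directions. We perturb $f$ independently on balls of radius $\rho$, where $\rho$ is exponentially small in $N$, but with a much smaller exponent. Although the perturbation is $C^r$-small, it moves directions by much more than the width of that thin set. Pre-orbits rarely come back to a given ball (Lemma \ref{returns}), so different preimages of a point behave independently. The probability that $q$ of them fail is then small enough to be summed over all points and covectors (Lemma \ref{slow}).

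\subsubsection{\bf{Construction of $g$}}
Given $g\in\End^2_m(M)$ and $y\in M$, the {\bf random pre-orbit} of $y$ is the Markov chain with $x_0=y$ in which $x_{j+1}\in g^{-1}(x_j)$ is chosen with probability $J_g(x_{j+1})^{-1}$. We denote its law by $\PP$ and the expectation by $\EE$. For $(y,\xi)$ in the unit cotangent bundle $S^*M$, we put $\xi_j=(Dg^j_{x_j})^*\xi$. Then
\begin{equation}\label{bs}
b_s(g^j)=\sup_{(y,\xi)\in S^*M}\EE\,|\xi_j|^{-2s}.
\end{equation}
A diffeomorphism $h$ acts on $S^*M$ by the map $\hat h$ that sends $(x,\xi)$ to the direction of $(Dh_x^{-1})^*\xi$ at $h(x)$. Let $\mu$ be the natural volume of $S^*M$.

Fix $f\in\End^r_m(M)$. Let $R=r$ if $r$ is finite, and let $R\geq2$ be an arbitrary integer otherwise. Choose, in this order:
\begin{itemize}
\item $\lambda>1$ with $J_f\geq\lambda^{2n}$, and $\theta=\lambda^{-2n}$;
\item $L\geq2$ bounding $\|Dg\|$, $\|Dg^{-1}\|$ and the Lipschitz constants of $Dg$ and $\log J_g$, for all $g$ in a $C^2$-neighborhood of $f$;
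\item $\delta>0$ with $(1-5\delta)\log\lambda>5\delta\log L$;
\item an integer $q$ with $\lambda^{q/2}>L^{8n}$;
\item an integer $k\geq1$ with $q\theta^k/(1-\theta)\leq\delta/4$ and $k\theta^k\leq\delta$.
\end{itemize}
In this subsection the constants $C$ and $c$ may depend on these choices. They do not depend on the points considered, nor on the quantities $\rho$, $N$, $u_i$ introduced below.

Since $n\geq2$, there are smooth divergence-free vector fields $X_1,\dots,X_p$ on $\R^n$, supported in $B(0,4)$, whose restrictions to $B(0,3)$ span the affine divergence-free fields. (Cut off a primitive of the closed $(n-1)$-form associated with each affine field.) For $u\in\R^p$, let $H_u$ be the time-one map of $\sum_a u^aX_a$. The volume preserving affine group is transitive on $S^*\R^n$. Hence $u\mapsto\hat H_u(\omega)$ is a submersion at $u=0$ for each $\omega$ based in $\overline{B(0,5/2)}$. By compactness there is $a_0>0$ such that, for all these $\omega$ and all Borel sets $E\subset S^*\R^n$,
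\begin{equation}\label{subm}
\mathrm{Leb}\{u:\ |u|\leq a_0,\ \hat H_u(\omega)\in E\}\leq C\,\mathrm{vol}(E).
\end{equation}

Fix a finite atlas in whose charts $m$ is the Lebesgue measure. For small $\rho$, cover $M$ by closed balls $B_i$ of radius $\rho$ in these charts, in such a way that the enlarged balls $5B_i$ split into at most $C$ families of pairwise disjoint balls. Let $u_i$ be independent random vectors, uniformly distributed in $\{|u|\leq\rho^R\}$. We write $\mathrm{Prob}$ for their joint law. Let $h_i$ be the copy of $H_{u_i}$ rescaled by the factor $\rho$ and supported in $4B_i$. Let $h$ be the composition of all the $h_i$, taken family by family, and define
$$g=h^{-1}\circ f.$$
Then $g\in\End^r_m(M)$, $J_g=J_f$ and $g^{-1}(y)=f^{-1}(h(y))$.

\begin{lema}\label{family}
Let $\kappa=pR+n$. For $\rho$ small the following hold.
\begin{enumerate}
\item[(i)] For all values of the parameters, $h$ is $C\rho$-close to the identity in the $C^R$ topology and moves points by at most $C\rho^{R+1}$.
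\item[(ii)] The restriction of $h$ to $M\setminus5B_i$ does not depend on $u_i$.
\item[(iii)] Let $\omega\in S^*M$ be based in $2B_i$ and let $E\subset S^*M$ be a Borel set. If all the parameters except $u_i$ are fixed, the probability that $\hat h(\omega)\in E$ is at most $C\rho^{-\kappa}\mu(E)$.
\end{enumerate}
\end{lema}

\begin{proof}
For $0\leq j\leq R$, the derivatives of order $j$ of $h_i-\mathrm{id}$ are bounded by $C\rho^{R+1-j}$. The number of families is bounded, so (i) holds for $h$ and for all partial compositions. Write $h=h''\circ h_i\circ h'$. The map $h'$ sends $M\setminus5B_i$ outside $4B_i$, which gives (ii). It also sends $2B_i$ into $\frac52B_i$, and $\hat h''$ distorts $\mu$ by a bounded factor. So (iii) follows from \eqref{subm}. The rescaling contributes the factor $\rho^{-n}$, and the law of $u_i$ contributes $\rho^{-pR}$.
\end{proof}

From now on $N$ is a large integer and
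$$\rho=\lambda^{-N/(2\kappa)}.$$

\begin{lema}\label{returns}
There are $c,\eta>0$ such that the following hold for $N$ large, for all values of the parameters, and for the random pre-orbit of any point.
\begin{enumerate}
\item[(i)] $\PP(x_j\in5B_i)\leq\theta^j+\rho^c$ for all $i$ and $j$.
\item[(ii)] $\PP(x_k\notin Y)\leq\delta$, where $Y=\{y:\ d(f^j(y),y)\geq\eta\mbox{ for }1\leq j\leq k\}$.
\end{enumerate}
\end{lema}

\begin{proof}
Proof of (i). There is $c_0>0$ such that $g$ is injective on every set of diameter at most $c_0$. Let $\ell$ be the largest integer with $L^\ell\,\mathrm{diam}(5B_i)\leq c_0$, and let $t=\min\{j,\ell\}$. Then $g^t$ is injective on $5B_i$. Given $x_{j-t}$, at most one of its preimages by $g^t$ lies in $5B_i$, and it is chosen with probability at most $\theta^t$. Finally, $\theta^\ell\leq\rho^c$ for a suitable $c$.

Proof of (ii). Suppose that $g^k(x)=x_0$ and $d(f^j(x),x)<\eta$, with $1\leq j\leq k$. For $N$ large, $x$ is within $C\eta$ of $g^{jk}(x)=g^{(j-1)k}(x_0)$, with $C$ independent of $\eta$. Distinct points of $g^{-k}(x_0)$ are uniformly separated. So if $\eta$ is small there is at most one such $x$ for each $j$. These points have total probability at most $k\theta^k\leq\delta$.
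\end{proof}

Fix $(y,\xi)\in S^*M$ with $y\in Y$, and let $z_1,\dots,z_D$ be the points of $f^{-k}(y)$. The set $g^{-k}(y)$ consists of points $z_1',\dots,z_D'$ with $d(z_a,z'_a)\leq C\rho^{R+1}$. Let $\omega_a\in S^*M$ be the direction of $(Dg^k_{z'_a})^*\xi$. We call the index $a$ {\bf slow} if the random pre-orbit started at $\omega_a$ satisfies
$$\PP(|\xi_N|\leq2\lambda^N)\geq\delta.$$

\begin{lema}\label{slow}
For $N$ large, $\mathrm{Prob}(\mbox{at least $q$ indices are slow})\leq C\lambda^{-qN/2}$.
\end{lema}

\begin{proof}
Since $D$ does not depend on $N$, it suffices to bound the probability that all the indices in a given set $I$ of cardinality $q$ are slow. Choose $i(a)$ with $z_a\in B_{i(a)}$, and let $Z=\bigcup_{a\in I}5B_{i(a)}$. These balls are pairwise disjoint, and $z'_a\in2B_{i(a)}$. The set $g^k(Z)$ lies within $C\rho$ of $y$. Since $y\in Y$, we get for all values of the parameters
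\begin{equation}\label{noreturn}
g^j(Z)\cap Z=\emptyset\quad\mbox{for }1\leq j\leq k.
\end{equation}

Fix all the parameters except $u_{i(a)}$, $a\in I$. By Lemma \ref{family}(ii), this fixes $h$ on the open set $M\setminus Z$. For $a\in I$, the computation of $\omega_a$ from $(y,\xi)$ uses $h$ only near the points $g(z'_a),\dots,g^k(z'_a)$, which are outside $Z$ by \eqref{noreturn}. Therefore $\omega_a$ is fixed too, and $\hat h(\omega_a)$ depends only on $u_{i(a)}$. In particular, the variables $\hat h(\omega_a)$, $a\in I$, are independent.

For $(z,\zeta)\in S^*M$, consider the random path $x_1,\dots,x_N$ with $x_1\in f^{-1}(z)$ and $x_{j+1}\in g^{-1}(x_j)$, each point $x$ being chosen with probability $J_f(x)^{-1}$. Let $A=D(f\circ g^{N-1})_{x_N}$, and let $\beta(z,\zeta)$ be the probability that
$$x_1,\dots,x_N\notin Z\quad\mbox{and}\quad|A^*\zeta|\leq4\lambda^N.$$
The function $\beta$ depends only on $h|_{M\setminus Z}$, so it is fixed. Along any path $|\det A|\geq\lambda^{2nN}$, hence $\|A\|\geq\lambda^{2N}$. The unit covectors with $|A^*\zeta|\leq4\lambda^N$ then lie within $4\lambda^{-N}$ of a hyperplane. By Fubini's theorem $\int\beta\,d\mu\leq C\lambda^{-N}$. So the set $E=\{\beta\geq\delta/2\}$ satisfies $\mu(E)\leq C\lambda^{-N}$.

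By \eqref{noreturn} and Lemma \ref{returns}(i), for $a\in I$ the random pre-orbit of $z'_a$ visits $Z$ at some time $1\leq j\leq N$ with probability at most
$$q\sum_{k<j\leq N}(\theta^j+\rho^c)\leq\frac\delta4+qN\rho^c\leq\frac\delta2.$$
Since $\|Dh\|\leq2$, it follows that $\hat h(\omega_a)\in E$ whenever $a$ is slow. By Lemma \ref{family}(iii), each of these $q$ independent events has probability at most $C\rho^{-\kappa}\lambda^{-N}=C\lambda^{-N/2}$. Integrating over the fixed parameters proves the lemma.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop1}}]
Let $t=N+k$, and take an $L^{-4t}$-dense subset of $S^*M|_Y$ with at most $CL^{8nt}$ elements. By the choice of $q$, we have $L^{8nt}\lambda^{-qN/2}\to0$. So for $N$ large, Lemma \ref{slow} gives a value of the parameters for which every element of this subset has fewer than $q$ slow indices. Fix the corresponding map $g$. For these elements
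$$\PP(|\xi_t|\leq2L^{-k}\lambda^N)\leq q\theta^k+\delta\leq2\delta.$$

If two elements of $S^*M$ are $L^{-4t}$-close, the inverse branches of $g$ pair their pre-orbits of length $t$, and paired points are $CL^{j-4t}$-close at time $j$. For $N$ large, paired pre-orbits have probabilities with ratio at most $2$, and values of $|\xi_t|$ that differ by at most $CtL^{-2t}\leq1$. Hence $\PP(|\xi_t|\leq L^{-k}\lambda^N)\leq4\delta$ for every element of $S^*M|_Y$. By Lemma \ref{returns}(ii) and the Markov property,
$$\PP(|\xi_{N+2k}|\leq L^{-2k}\lambda^N)\leq5\delta\quad\mbox{for every }(y,\xi)\in S^*M.$$
Since always $|\xi_j|\geq L^{-j}$, we obtain
$$\EE\log|\xi_{N+2k}|\geq N\big((1-5\delta)\log\lambda-5\delta\log L\big)-2k\log L,$$
which is at least $1$ for $N$ large. The variable $\log|\xi_{N+2k}|$ is uniformly bounded, and $e^{-v}\leq1-v+v^2$ for $|v|\leq1$. So \eqref{bs} gives $b_s(g^{N+2k})<1$ for $s$ small. By Lemma \ref{family}(i), $g$ tends to $f$ in the $C^R$ topology as $N\to\infty$.
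\end{proof}

\subsection{Exactness}\label{ss2}

In this subsection $s\in(0,1)$ is fixed.

\begin{prop}\label{prop2}
Every $f\in\V_s\cap\End^r_m(M)$ is a $C^r$-limit of exact maps in $\V_s\cap\End^r_m(M)$.
\end{prop}

\subsubsection{\bf{Sketch of the Proof}}
The tail $\sigma$-algebra of a map in $\V_s$ has finitely many atoms, and their indicator functions lie in a Sobolev space (Lemma \ref{atoms}). We compose $f$ with a diffeomorphism $h$ supported in a small ball. If $h$ moved an atom of the new map, the displaced piece would be carried forward by the transfer operator, which dilutes it to non-integer values. Its later returns are too small to restore the values $0$ and $1$. Hence the new atoms are $h$-invariant unions of the old ones (Lemma \ref{rigid}), and a suitable $h$ lowers their number. The separation between early and late returns is in the spirit of the study of small holes in \cite{kl}.

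\subsubsection{\bf{The transfer operator}}
For $W\subset M$ define
$$[\varphi]_{s,W}^2=\int_W\!\int_W\frac{|\varphi(x)-\varphi(y)|^2}{d(x,y)^{n+2s}}\,dm(x)\,dm(y).$$
Put $[\varphi]_s=[\varphi]_{s,M}$ and $\|\varphi\|_s=\|\varphi\|_{L^2}+[\varphi]_s$. This is a norm for the Sobolev space $H^s$, equivalent to $\|\Lambda^s\varphi\|_{L^2}$, where $\Lambda=(1+\Delta)^{1/2}$ and $\Delta\geq0$ is the Laplacian. The space $H^s$ contains the Lipschitz functions and embeds compactly in $L^2$.

\begin{lema}\label{sobolev}
There is $C>0$ with the following properties.
\begin{enumerate}
\item[(i)] $\|\varphi-\int\varphi\,dm\|_{L^2}\leq C[\varphi]_s$.
\item[(ii)] $[\varphi\circ h^{-1}]_s\leq2[\varphi]_s$ for all $h$ in a fixed $C^1$-neighborhood of the identity.
\item[(iii)] $[a\varphi]_s\leq\|a\|_\infty[\varphi]_s+C\,\mathrm{Lip}(a)\|\varphi\|_{L^2}$ for every Lipschitz function $a$.
\item[(iv)] If $w$ vanishes outside a ball $B$ of small radius $\rho$, then $\|w\|_{L^2}\leq C\rho^s[w]_{s,2B}$ and $\|w\|_s\leq C[w]_{s,2B}$.
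\end{enumerate}
\end{lema}

\begin{proof}
Item (i) holds because $d$ is bounded, and (ii) is a change of variables. Item (iii) follows from the triangle inequality and the integrability of $d(x,\cdot)^{2-n-2s}$. For (iv), the pairs in $B\times(2B\setminus B)$ contribute at least $C^{-1}\rho^{-2s}\|w\|^2_{L^2}$ to $[w]^2_{s,2B}$. The pairs outside $2B\times2B$ contribute at most $C\rho^{-2s}\|w\|_{L^2}^2$ to $[w]_s^2$.
\end{proof}

For a covering $F$, let $U_F\varphi=\varphi\circ F$, and let
$$P_F\varphi(y)=\sum_{F(x)=y}\frac{\varphi(x)}{J_F(x)}$$
be its adjoint in $L^2$. We have $P_{F\circ G}=P_FP_G$. If $F$ is conservative, then $U_F$ is an isometry of $L^2$ and $P_F$ has norm one. We need two classical results.

\begin{thm}[Seeley, \cite{s1,s2}]\label{seeley}
For real $t$, $\Lambda^t$ is a classical pseudodifferential operator with principal symbol $|\xi|^t$. The norm on $L^2$, modulo compact operators, of a classical pseudodifferential operator of order zero equals the maximum modulus of its principal symbol on $S^*M$.
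\end{thm}

\begin{thm}[Ionescu Tulcea--Marinescu, \cite{im,h}]\label{itm}
Let $P$ be a bounded operator on $H^s$ with $\|P\varphi\|_{L^2}\leq\|\varphi\|_{L^2}$. Suppose that $\|P^N\varphi\|_s\leq\frac12\|\varphi\|_s+C\|\varphi\|_{L^2}$ for some $N$ and $C$, and all $\varphi$. Then $H^s=\mathcal E\oplus\mathcal F$, where both subspaces are closed and invariant, $\mathcal E$ is spanned by finitely many eigenfunctions with eigenvalues of modulus one, and $P|_{\mathcal F}$ has spectral radius less than one.
\end{thm}

For smooth maps, the quasi-compactness in the next lemma is due to Tsujii \cite{t2}. We include a proof that covers $C^2$ maps.

\begin{lema}\label{atoms}
Let $f\in\V_s$. The tail $\sigma$-algebra $\mathcal T$ of $f$ is generated, modulo null sets, by a finite partition into atoms of positive volume. Their indicator functions belong to $H^s$ and are permuted by $U_f$ and by $P_f$. Let $\Pi$ be the conditional expectation with respect to $\mathcal T$, and $Q=I-\Pi$. Then $Q$ commutes with $P_f$, and there are $C>0$ and $\tau<1$ such that
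\begin{equation}\label{gap}
\|P_f^jQ\varphi\|_s\leq C\tau^j\|\varphi\|_s\quad\mbox{for all }j\geq0\mbox{ and }\varphi\in H^s.
\end{equation}
\end{lema}

\begin{proof}
First let $G$ be a smooth covering, not necessarily conservative. Then $P_G$ is bounded on $H^s$. Let $\mathcal K$ be the kernel of $\Lambda^{-2s}$, which is smooth off the diagonal. The operator $P_G\Lambda^{-2s}U_G$ has kernel
$$(y,y')\mapsto\sum_{G(x)=y,\ G(x')=y'}\frac{\mathcal K(x,x')}{J_G(x)J_G(x')}.$$
This is smooth off the diagonal. Near the diagonal, the only singular terms are those where $x$ and $x'$ come from the same inverse branch. Each of them represents $\Lambda^{-2s}$ transported by that branch and divided by $J_G$. So $P_G\Lambda^{-2s}U_G$ is a classical pseudodifferential operator with principal symbol $\sum_{G(x)=y}J_G(x)^{-1}|DG_x^*\xi|^{-2s}$.

Let $T=\Lambda^sP_G\Lambda^{-s}$. By Theorem \ref{seeley}, the norm of $TT^*$ modulo compact operators is $b_s(G)$, so that of $T$ is $b_s(G)^{1/2}$. A compact operator $S$ on $H^s$ satisfies $\|S\varphi\|_s\leq\varepsilon\|\varphi\|_s+C_\varepsilon\|\varphi\|_{L^2}$ for every $\varepsilon>0$. Hence
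\begin{equation}\label{ly}
\|P_G\varphi\|_s\leq C_0\,b_s(G)^{1/2}\|\varphi\|_s+C_G\|\varphi\|_{L^2},
\end{equation}
where $C_0$ comes from the equivalence of norms and does not depend on $G$.

By submultiplicativity there is $N$ with $C_0\,b_s(f^N)^{1/2}<1/8$. Take a smooth $G$ that is $C^1$-close to $f^N$ and satisfies the same bound. By Remark \ref{rk1}(b), $f^N=G\circ h$ for a $C^2$ diffeomorphism $h$ that is $C^1$-close to the identity. Since $P_h\varphi=(\varphi/J_h)\circ h^{-1}$, Lemma \ref{sobolev}(ii),(iii) gives $\|P_h\varphi\|_s\leq4\|\varphi\|_s+C\|\varphi\|_{L^2}$. Together with \eqref{ly},
$$\|P_f^N\varphi\|_s\leq\tfrac12\|\varphi\|_s+C\|\varphi\|_{L^2}.$$
The same factorization applied to $f$ shows that $P_f$ is bounded on $H^s$. So Theorem \ref{itm} gives a splitting $H^s=\mathcal E\oplus\mathcal F$.

The operator $U_f^jP_f^j$ is the conditional expectation with respect to $f^{-j}(\mathcal B)$. Therefore $\|P_f^j\varphi\|_{L^2}\to\|\Pi\varphi\|_{L^2}$. It follows that $\Pi$ fixes the eigenfunctions spanning $\mathcal E$ and vanishes on $\mathcal F$. Thus, on $H^s$, $\Pi$ is the projection onto $\mathcal E$ along $\mathcal F$. This gives \eqref{gap} and the commutation. As $H^s$ is dense in $L^2$, we get $L^2(\mathcal T)=\mathcal E$. So $\mathcal T$ is finite and the indicators of its atoms lie in $H^s$. The preimages of the atoms form a partition into the same number of non-null sets of $\mathcal T$. Hence $U_f$ permutes the indicators, and so does $P_f$, because $P_fU_f=I$.
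\end{proof}

We call these sets the {\bf atoms of $f$} and denote their number by $\nu(f)$. Thus $f$ is exact if and only if $\nu(f)=1$. All relations between atoms are understood modulo null sets.

\subsubsection{\bf{Construction of $g$}}

\begin{lema}\label{rigid}
Given $f\in\V_s$, there is an integer $K$ with the following property. Let $z$ be such that $f(z),\dots,f^K(z)$ are distinct, and let $B$ be a sufficiently small ball centered at $z$. If $h$ is a smooth conservative diffeomorphism supported in $B$ and $g=f\circ h\in\V_s$, then every atom of $g$ is $h$-invariant and is a union of atoms of $f$.
\end{lema}

\begin{proof}
Write $P=P_f$, and let $\Pi$, $Q$ and $\tau$ be given by Lemma \ref{atoms} for $f$. Fix $\ell\geq1$ with $J_{f^\ell}\geq4$. In this proof the constants $C$ depend only on $f$ and $s$. Let $K\geq\ell$. Take the radius $\rho$ of $B$ so small that the sets $f^i(2B)$, $1\leq i\leq K$, are pairwise disjoint, and $f^\ell$ is $C$-bi-Lipschitz on $2B$. Put
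$$\varepsilon=K\rho^s+\tau^K.$$

By Lemma \ref{atoms} applied to $g$, the indicator of any atom of $g$ belongs to a periodic sequence $(\chi_j)_{j\in\Z}$ of indicators in $H^s$ with $\chi_{j+1}=P_g\chi_j=P(\chi_j\circ h^{-1})$. Let
$$w_j=\chi_j\circ h^{-1}-\chi_j,\qquad\sigma=\max_j\|w_j\|_s<\infty.$$
The functions $w_j$ vanish outside $B$, and $|w_j|\leq1$. After shifting the indices we may assume that $\sigma=\|w_0\|_s$. We shall prove that $\sigma=0$.

From $\chi_{j+1}=P\chi_j+Pw_j$ we get, for every $t\geq1$,
\begin{equation}\label{duhamel}
\chi_j=\sum_{i=1}^tP^iw_{j-i}+P^t\chi_{j-t}.
\end{equation}
Apply $Q$ and let $t\to\infty$. By \eqref{gap}, $Q\chi_j=\sum_{i\geq1}P^iQw_{j-i}$. By Lemma \ref{sobolev}(iv), each of the first $K$ terms of this series has $L^2$ norm at most $C\rho^s\sigma$. Therefore
\begin{equation}\label{small}
\|Q\chi_j\|_s\leq C\sigma\qquad\mbox{and}\qquad\|Q\chi_j\|_{L^2}\leq C\varepsilon\sigma.
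\end{equation}

\noindent{\bf Claim:} For every $j$, the function $P^K\chi_j$ differs from an integer-valued function by a function of $H^s$ norm at most $C\varepsilon\sigma$.

On an atom $A$ of $f$, the function $\Pi\chi_j$ is a constant $c_A$, while $\chi_j$ takes integer values. So $\mathrm{dist}(c_A,\Z)\,m(A)^{1/2}\leq\|Q\chi_j\|_{L^2}$, and each $c_A$ is within $C\varepsilon\sigma$ of an integer. The operator $P^K$ merely permutes the finitely many functions $1_A\in H^s$. Hence $P^K\Pi\chi_j$ is within $C\varepsilon\sigma$, in $H^s$, of an integer combination of them. Moreover $\|P^KQ\chi_j\|_s\leq C\tau^K\|Q\chi_j\|_s\leq C\tau^K\sigma$. This proves the claim.

\smallskip

Now use \eqref{duhamel} with $j=\ell$ and $t=K$. Since $\chi_\ell$ is integer-valued, the claim gives a real function $e$ with $\|e\|_s\leq C\varepsilon\sigma$ such that
$$\sum_{i=1}^KP^iw_{\ell-i}-e\quad\mbox{is integer-valued.}$$
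The $i$-th term of the sum is supported in $f^i(B)$. So on $W=f^\ell(2B)$ the sum reduces to $v=P^\ell w_0$. On $2B$ we have $v\circ f^\ell=w_0/J_{f^\ell}$, hence $|v|\leq1/4$ on $W$. Thus, for almost all $x,y\in W$, the number $v(x)-v(y)$ has modulus at most $1/2$ and differs from $e(x)-e(y)$ by an integer. This forces
$$|v(x)-v(y)|\leq|e(x)-e(y)|.$$
Using Lemma \ref{sobolev}(iii),(iv) and the change of variables $f^\ell$, we conclude that
$$\sigma=\|w_0\|_s\leq C\,\|w_0/J_{f^\ell}\|_s\leq C\,[w_0/J_{f^\ell}]_{s,2B}\leq C\,[v]_{s,W}\leq C\,[e]_s\leq C\varepsilon\sigma.$$
Choose $K$ large and then $\rho$ small, so that the last factor $C\varepsilon$ is less than one. Then $\sigma=0$. This means that each $\chi_j$ is $h$-invariant, and by \eqref{small} also that $\chi_j=\Pi\chi_j$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop2}}]
Suppose that $\nu(f)\geq2$. It suffices to find $g\in\V_s\cap\End^r_m(M)$, arbitrarily $C^r$-close to $f$, with $\nu(g)<\nu(f)$. The proposition then follows after finitely many such steps.

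Let $\Gamma$ be the set of points having no neighborhood contained in a single atom of $f$. It is non-empty because $M$ is connected. Since $f$ is a local diffeomorphism that permutes the atoms, $f^{-1}(\Gamma)\subset\Gamma$. Every point has at least two preimages, and at most one of them is periodic. So $\Gamma$ contains a non-periodic point $y$. Let $K$ be given by Lemma \ref{rigid} and take $z\in f^{-K}(y)$. Then $z\in\Gamma$, and $f(z),\dots,f^K(z)$ are distinct.

Let $B$ be a small open ball centered at $z$, as in Lemma \ref{rigid}. Some atom $A$ satisfies $0<m(A\cap B)<m(B)$. The smooth divergence-free vector fields with compact support in $B$ span the tangent space at each point of $B$. If the flow of each of them preserved $A$ for all small times, the distributional derivatives of $1_A$ would vanish on $B$, which is impossible. So there are conservative diffeomorphisms $h$, supported in $B$ and arbitrarily $C^\infty$-close to the identity, that do not preserve $A$. As $\V_s$ is open, we may assume that $g=f\circ h\in\V_s$. By Lemma \ref{rigid}, the atoms of $g$ are unions of atoms of $f$, and $A$ is not one of them. Hence $\nu(g)<\nu(f)$.
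\end{proof}

\subsection{Robustness}\label{ss3}

\begin{prop}\label{prop3}
If $f\in\V_s$ is exact, then $f$ has a neighborhood $\mathcal U_f$ in $C^1(M,M)$ for which items 1) and 2) of Theorem \ref{principal} hold, and $\mathcal U_f\cap\End^2_m(M)\subset\V_s$.
\end{prop}

\subsubsection{\bf{Sketch of the Proof}}
The transfer operator of a $C^1$ map $g$ need not act on $H^s$, because $J_g$ is merely continuous. So we average over the preimages by $g$ with weights borrowed from $f$. This operator makes the oscillation of a positive function decay faster than its integral (Lemma \ref{markov}). Consequently the iterates of a bump function are positive on most of $M$.

\subsubsection{\bf{Construction of the averaging operator}}

\begin{lema}\label{markov}
Let $f\in\V_s$ be exact. There are $N\geq1$ and a neighborhood $\mathcal U_f$ of $f$ in $C^1(M,M)$, consisting of coverings, such that each $g\in\mathcal U_f$ admits a positive linear operator $\mathcal L$ on $H^s$ with these properties:
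\begin{enumerate}
\item[(i)] $\mathcal L\varphi(y)$ is a convex combination of the values of $\varphi$ on $g^{-N}(y)$;
\item[(ii)] $[\mathcal L\varphi]_s\leq\frac12[\varphi]_s$;
\item[(iii)] $\int\mathcal L\varphi\,dm\geq\frac34\int\varphi\,dm$ if $\varphi\geq0$.
\end{enumerate}
\end{lema}

\begin{proof}
Here $Q\varphi=\varphi-\int\varphi\,dm$. By \eqref{gap} and Lemma \ref{sobolev}(i), there is $N$ such that $[P_f^N\varphi]_s\leq\frac14[\varphi]_s$ for all $\varphi\in H^s$. For $g$ close to $f$, Remark \ref{rk1}(b) gives $g^N=f^N\circ h$, where $h$ satisfies Lemma \ref{sobolev}(ii) and $J_h\geq3/4$. Define
$$\mathcal L\varphi(y)=P_f^N(\varphi\circ h^{-1})(y)=\sum_{g^N(x)=y}\frac{\varphi(x)}{J_{f^N}(h(x))}.$$
The weights add up to one by Remark \ref{rk1}(a), which gives (i). Item (ii) follows from the choice of $N$ and $h$. For (iii), note that $\int\mathcal L\varphi\,dm=\int\varphi\,J_h\,dm$.
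\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop3}}]
Take $\mathcal U_f$ as in Lemma \ref{markov}, and reduce it so that $\mathcal U_f\cap\End^2_m(M)\subset\V_s$.

Proof of 1). Let $g\in\mathcal U_f$, and let $\varphi\geq0$ be a Lipschitz function supported in $V$ with integral one. The function $\mathcal L^j\varphi$ vanishes outside $g^{Nj}(V)$, and its integral is at least $(3/4)^j$. By Lemma \ref{sobolev}(i),
$$m\big(M\setminus g^{Nj}(V)\big)^{1/2}\Big(\frac34\Big)^j\leq\Big\|\mathcal L^j\varphi-\int\mathcal L^j\varphi\,dm\Big\|_{L^2}\leq C\,2^{-j}[\varphi]_s.$$
So $m(M\setminus g^{Nj}(V))=O((4/9)^j)$. The same argument for the open sets $g^i(V)$, $0<i<N$, covers the remaining iterates. In particular, $g^j(V)$ meets any given non-empty open set for all large $j$. By Baire's theorem $g$ has a dense forward orbit.

Proof of 2). Let $g\in\mathcal U_f\cap\End^2_m(M)$. By Lemma \ref{atoms}, the indicators of its atoms lie in $H^s$ and are permuted by $U_g^N$. Lemma \ref{markov}(i) gives $\mathcal LU_g^N=I$, so $\mathcal L$ permutes them too. By Lemma \ref{markov}(ii) their seminorms vanish. Hence $\nu(g)=1$ and $g$ is exact. The correlation in item 2) equals $\int P_g^j(\varphi-\int\varphi\,dm)\,\psi\,dm$, and \eqref{gap} applied to $g$ gives the stated bound.
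\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{principal}}]
Let $\mathcal O^r$ be the set of exact maps in $\End^r_m(M)\cap\bigcup_{0<s<1}\V_s$. It is $C^r$-dense by Propositions \ref{prop1} and \ref{prop2}. By Proposition \ref{prop3} it is $C^1$-open in $\End^r_m(M)$, and its elements satisfy items 1) and 2).
\end{proof}

\section{Proof of Theorem \ref{teoB}}\label{sec3}

A {\bf dominated splitting} of index $i$, $0<i<n$, for a covering $f$ is an invariant splitting $E\oplus F$ of the tangent spaces along every full orbit, with $\dim E=i$, such that for some $\ell\geq1$ we have $|Df^\ell(v)|\leq\frac12|Df^\ell(w)|$ for all unit vectors $v\in E$ and $w\in F$. Order the eigenvalues of a periodic orbit so that $|\lambda_1|\leq\dots\leq|\lambda_n|$. Such a splitting forces $|\lambda_i|<|\lambda_{i+1}|$. As in \cite{bdp}, we rule it out with non-real eigenvalues. We also use the following classical result.

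\begin{thm}[Moser, \cite{mo}]\label{moser}
Given two probability measures with smooth positive densities on a closed connected manifold, some smooth diffeomorphism isotopic to the identity sends the first to the second.
\end{thm}

\begin{proof}[\textbf{Proof of Theorem \ref{teoB}}]
A non-invertible $C^1$ map without critical points is a covering with at least two sheets, and so are its smooth $C^1$-approximations. Thus the condition is necessary.

Conversely, let $\pi$ be a smooth covering with at least two sheets. The measure $\pi_*m$ has a smooth positive density. By Theorem \ref{moser} there is $h_0$ isotopic to the identity with $f=h_0\circ\pi\in\End^\infty_m(M)$. We now modify $f$ by composing it on the left with flows of divergence-free vector fields. This preserves the homotopy class and the invariance of $m$. Since $n\geq2$, compositions of such flows supported in a connected open set send any tuple of distinct points of that set to any other. Also, by cutting off linear fields, they realize any derivative of determinant one at a given point, fixing that point and with arbitrarily small support.

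First arrange that $f$ has a fixed point. Take a coordinate ball $B$ around it, and a smaller ball $B'\subset B$ on which $f$ is injective and such that $f(B')\subset B$. Choose distinct points $p_i,p_i'\in B'$, for $1\leq i<n$. By a modification supported in $B$, arrange that $f(p_i)=p_i'$ and $f(p'_i)=p_i$. In these coordinates $\det Df$ has constant sign on $B'$, so $\det Df^2_{p_i}>1$. A further modification near $p_i$ turns $Df^2_{p_i}$ into any matrix with the same determinant. We choose one without eigenvalues of modulus one, whose eigenvalues $\lambda_i$ and $\lambda_{i+1}$ are non-real and conjugate, and whose other eigenvalues have moduli different from $|\lambda_i|$.

These periodic orbits and these properties of their eigenvalues persist in a $C^1$-neighborhood of $f$. So no map in this neighborhood has a dominated splitting of any index. By Theorem \ref{principal}, the neighborhood contains a map of $\mathcal O^\infty$ homotopic to $\pi$.
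\end{proof}

\end{document}
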